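# Coordinates Adapted to Complex Vector Fields: A Measurable Newlander–Nirenberg Theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study almost complex structures on $\mathbb C^n$ that are merely measurable and are uniformly close to the standard structure. We characterize those that admit holomorphic coordinates near the identity, and we control these coordinates using only an $L^\infty$ norm. This is a several variable form of the measurable Riemann mapping theorem, for small dilatation. It follows that a continuous almost complex structure with vanishing Nijenhuis tensor is a complex structure as soon as it lies in $W^{1,q}$ or $H^{1/2,2q}$ for some $q>1$. The order $1/2$ is the least at which the Nijenhuis tensor can be defined. We also characterize the integrable structures of class $C^\alpha$ for every $\alpha>0$; earlier results required $\alpha>1/2$.

## 1. Introduction

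Let $J$ be an almost complex structure on a manifold of real dimension $2n$. If $J$ is smooth, holomorphic coordinates exist exactly when the Nijenhuis tensor $N_J$ vanishes [NN]. If $n=1$, there is no integrability condition, and the measurable Riemann mapping theorem [Mo, AB] shows that no regularity is needed either. For $n\ge2$ we consider three questions.

1. Does $N_J=0$ yield holomorphic coordinates whenever $J$ is regular enough for $N_J$ to be defined?
2. What replaces the condition $N_J=0$ when $J$ is rougher than this, for example merely continuous or measurable?
3. Can the size and distortion of the coordinate chart be controlled without any bound on the derivatives or the modulus of continuity of $J$?

We answer these questions for structures of small oscillation, and so in particular for continuous structures. In the first question we leave open an endpoint in the integrability exponent. Some restriction on the oscillation is necessary (Example 8.2). The main work goes into the third question.

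The regularity required in the Newlander–Nirenberg theorem was lowered to $C^{1,\alpha}$ by Nijenhuis and Woolf [NW]. Proofs giving the sharp gain of one derivative are due to Malgrange [Ma] and Webster [We]. To our knowledge, the weakest hypotheses so far are those of Hill and Taylor [HT]. They treat $C^\alpha$ structures with $\alpha>1/2$, and certain Sobolev classes that embed in a Hölder space. See also Yao [Y].

Street [St1] adapted Malgrange's method to find coordinates in which real vector fields have optimal regularity. This is the basis of his quantitative Newlander–Nirenberg theorem [St2]. He pointed out that rougher data would seem to call for generalized solutions. Street and Yao [SY] carried this out for real vector fields of any positive Hölder regularity. Here we treat the complex problem, with no regularity at all.

**Remark 1.1.** The proofs of Malgrange and Webster change variables and estimate the structure in the new coordinates. That is not possible here. For instance, $(z_1|z_1|^\epsilon,z_2)$ is a chart for a structure that is $O(\epsilon)$-close to the standard one, yet it is neither bi-Lipschitz nor quasiconformal.

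Our proof nevertheless uses ideas from both. The operator $P$ below is a linear version of Malgrange's gauge condition, and we use a rapid iteration on shrinking domains, as Webster does. Section 6.1 is an argument of Reifenberg type, in the spirit of the transformation theorem of [CJN].

## 2. Results

Throughout, $n\ge2$. We write $B(x,t)$ for balls in $\mathbb C^n$, $B_t=B(0,t)$, and $z$ for the identity map. Also $\partial_j=\partial/\partial z^j$ and $\bar\partial_j=\partial/\partial\bar z^j$.

An almost complex structure near the standard one on an open set $U\subseteq\mathbb C^n$ is described by a small matrix $\mu=(\mu_j^k)\in L^\infty(U)$. Its $(0,1)$ vector fields and $(1,0)$ forms are spanned by
$$L_j=\bar\partial_j-\sum_k\mu_j^k\partial_k,\qquad \theta^k=dz^k+\sum_j\mu_j^k\,d\bar z^j .$$
For any function $f$,
$$df=\sum_k\partial_kf\;\theta^k+\sum_jL_jf\;d\bar z^j. \tag{2.1}$$
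A *chart* for $\mu$ is a $W^{1,2}_{\rm loc}$ homeomorphism $w$ onto an open subset of $\mathbb C^n$ that solves the Beltrami system $Lw=0$.

For smooth $\mu$ we have
$$[L_i,L_j]=-\sum_kN_{ij}^k(\mu)\,\partial_k,\qquad N_{ij}^k(\mu):=L_i\mu_j^k-L_j\mu_i^k .$$
For measurable $\mu$, the expression $L_iL_jf$ is not defined even when $f$ is smooth. We therefore test the commutator on solutions of an elliptic equation. Set
$$P=\sum_j\partial_jL_j=\tfrac14\Delta-\sum_{j,k}\partial_j\,\mu_j^k\,\partial_k .$$

**Definition 2.1.** We call $\mu$ *involutive* on $U$ if the following holds. Whenever $V\subseteq U$ is open and $f\in W^{1,2}_{\rm loc}(V)$ satisfies $Pf=0$, we have $L_jf\in W^{1,2}_{\rm loc}(V)$ and $L_iL_jf=L_jL_if$ for all $i,j$.

### 2.1. Qualitative Results

**Theorem 2.2 (The Local Theorem).** *Fix $q>1$. There are constants $\sigma>0$ and $0<\epsilon\le\epsilon'$, depending only on $n$ and $q$, such that the following are equivalent whenever $\|\mu\|_{L^\infty(U)}\le\epsilon$.*

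*(i) Each $x\in U$ is the center of a ball $B(x,t)\subseteq U$ on which there is a chart $w$ with $|w-z|\le\sigma t$.*

*(ii) Near each point, $\mu$ is the a.e. limit of smooth $\mu_\nu$ with $\|\mu_\nu\|_\infty\le\epsilon'$ and $N(\mu_\nu)=0$.*

*(iii) Near each point, $\mu$ is the a.e. limit of smooth $\mu_\nu$ with $\|\mu_\nu\|_\infty\le\epsilon'$ and $\|N(\mu_\nu)\|_{L^q}\to0$.*

*(iv) $\mu$ is involutive.*

The next result gives two criteria that can be checked directly. The Bessel potential spaces $H^{s,r}$, and the meaning of $N(\mu)$ on them, are recalled in Section 5.

**Theorem 2.3.** *The constant $\epsilon$ can be chosen so that the conditions of Theorem 2.2 hold if $\|\mu\|_\infty\le\epsilon$ and one of the following holds.*

*(a) $\mu\in H^{1/2,2q}_{\rm loc}$, and $N(\mu)=0$ as a distribution.*

*(b) There is a measurable $h$ with $\|h-1\|_\infty\le\epsilon$ such that $h\,\theta^1\wedge\dots\wedge\theta^n$ is closed as a distribution.*

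For smooth structures, the criterion in (b) is classical; see for example [Hi]. Here it involves no regularity of $\mu$ or $h$.

**Theorem 2.4 (The Global Theorem).** *Let $J$ be a continuous almost complex structure on a smooth $2n$-manifold $M$. Suppose that one of the following holds.*

*(a) $J\in H^{1/2,2q}_{\rm loc}$ for some $q>1$, and $N_J=0$.*

*(b) Near each point there is a continuous, nowhere vanishing, closed $(n,0)$ form.*

*(c) $J$ is a locally uniform limit of smooth almost complex structures $J_\nu$ with $N_{J_\nu}\to0$ in $L^q_{\rm loc}$, for some $q>1$.*

*Then $M$ has a unique complex manifold structure, compatible with its topology, whose holomorphic functions are the $W^{1,2}_{\rm loc}$ solutions of $df\circ J=i\,df$. Its charts lie in $W^{1,p}_{\rm loc}$ for all $p<\infty$, and are locally bi-Hölder with every exponent less than $1$.*

**Remark 2.5.** The regularity in (a) holds if $J$ is continuous and lies in $W^{1,q}_{\rm loc}$ for some $q>1$, or in $H^s_{\rm loc}$ for some $s>1/2$. These thresholds do not depend on the dimension. The order $1/2$ cannot be lowered (Example 8.1). We do not know whether $q=1$ can be allowed.

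### 2.2. Quantitative Results

**Theorem 2.6 (The Quantitative Theorem).** *Fix $0<\gamma\le 1/(100n)$ and $2n/\gamma\le p<\infty$. There are $\epsilon_0,C>0$, depending only on $n,\gamma,p$, with the following property. If $\mu$ is involutive on $B_3$ and $\|\mu\|_\infty\le\epsilon_0$, then there is $w\in W^{1,p}(B_{1/2};\mathbb C^n)$ such that:*

*(a) $Lw=0$.*

*(b) $\|w-z\|_{W^{1,p}(B_{1/2})}\le C\|\mu\|_\infty^{3/4}$.*

*(c) $\frac12|x-y|^{1+\gamma}\le|w(x)-w(y)|\le C|x-y|^{1-\gamma}$ for $x,y\in B_{1/2}$. In particular, $w$ is a chart.*

*(d) If $V\subseteq B_{1/2}$ is open and $f\in W^{1,2}_{\rm loc}(V)$ satisfies $Lf=0$, then $f\circ w^{-1}$ is holomorphic on $w(V)$.*

**Remark 2.7.** The hypotheses are invariant under dilations. The theorem appears to be new even for smooth integrable structures, since no constant depends on a derivative of $\mu$.

## 3. Outline of the proof

Suppose that $w$ is close to $z$, that $Pw=0$, and that the error $Lw$ has size $\eta$. Let $\rho=(\rho_j)$ be the error in one component of $w$.

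**Goal:** Solve $Lu=\rho$ up to an error that is smaller than $\eta$ by a power of $\eta$.

**Step 1:** Involutivity implies that $\rho$ solves an elliptic system. Hence $\rho$ is Hölder continuous, although $\mu$ and $\nabla w$ need not be.

**Step 2:** At each scale above a power of $\eta$, the map $w$ is close to an invertible complex affine map. So $w$ has a Hölder continuous approximate inverse.

**Step 3:** By Steps 1 and 2, the form $\sum\rho_j\,d\bar z^j$ can be written as $w^*\beta+df+E$. Here $\beta$ is a *smooth* form on the target of $w$, and $E$ is much smaller than $\eta$. This decomposition takes the place of a change of variables.

**Step 4:** The $(0,1)$ part of $\beta$ is nearly $\bar\partial$-closed. We solve $\bar\partial v\approx\beta^{0,1}$ for the standard structure on a ball in the target, and take $u=f+v\circ w$.

We then subtract $u$, restore the equation $Pw=0$, and repeat. All elliptic estimates for the rough operators are made in the original coordinates, where $\mu$ stays small in $L^\infty$.

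## 4. Results from earlier papers

We use the elliptic estimates of Lemma A.1, and the following theorem of Hörmander [Hö].

**Proposition 4.1.** *Let $B\subset\mathbb C^n$ be a ball of radius at most $1$, and let $k\ge1$. Every $\bar\partial$-closed $(0,k)$ form $G\in L^2(B)$ equals $\bar\partial v$ for some $v$ with $\|v\|_{L^2(B)}\le C_n\|G\|_{L^2(B)}$.*

We also use standard facts about the degree. Let $w\in W^{1,p}(B_3;\mathbb C^n)$, with $p>2n$ and $|w-z|\le1/16$. Then $w(B_3)\supseteq B_2$, and
$$\int w^*\Theta=\int\Theta \tag{4.1}$$
for every continuous $2n$-form $\Theta$ with compact support in $B_2$.

Now let $\Psi$ be a smooth form with compact support in $B_2$. Let $\alpha$ be a form and $f$ a function, both of class $W^{1,p}$ near $w^{-1}(\operatorname{supp}\Psi)$. When the degrees match,
$$\int\alpha\wedge w^*d\Psi=\pm\int d\alpha\wedge w^*\Psi,\qquad \int df\wedge w^*d\Psi=0. \tag{4.2}$$
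Both (4.1) and (4.2) follow from the smooth case by mollification.

## 5. Function Spaces

Fix a smooth $\varphi\ge0$ with compact support in $B_1$ and integral $1$. Set $\varphi_\tau=\tau^{-2n}\varphi(\cdot/\tau)$.

Let $H^{s,r}=(1-\Delta)^{-s/2}L^r$ and $H^s=H^{s,2}$. The inclusions behind Remark 2.5 are the Gagliardo–Nirenberg inequalities [BM]:
$$L^\infty\cap W^{1,q}\subset H^{1/2,2q}\quad(q>1),\qquad L^\infty\cap H^s\subset H^{1/2,4s}\quad(s>1/2).$$

For $a,b\in H^{1/2}_{\rm loc}$ and a first order derivative $\partial$, define the distribution $a\,\partial b$ by $\langle a\,\partial b,\psi\rangle=\langle\partial b,a\psi\rangle$. This defines $N(\mu)$ and $N_J$ for bounded structures in $H^{1/2}_{\rm loc}$. The next lemma is a commutator estimate of the type used in [DL].

**Lemma 5.1.** *Let $q>1$ and $a,b\in H^{1/2,2q}(\mathbb C^n)$. As $\tau\to0$,*
$$\mathcal C_\tau(a,b):=(a\,\partial b)*\varphi_\tau-(a*\varphi_\tau)\,\partial(b*\varphi_\tau)\longrightarrow0\quad\text{in }L^q .$$

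*Proof.* Set
$$Sa(x)^2=\int|a(x)-a(y)|^2|x-y|^{-2n-1}\,dy .$$
By Stein [Ste], $\|Sa\|_{2q}\le C\|a\|_{H^{1/2,2q}}$.

The value $\mathcal C_1(a,b)(0)$ is a bounded bilinear form on $H^{1/2}(B_2)$, and it is unchanged when constants are added to $a$ or $b$. It is therefore bounded by the product of the Gagliardo seminorms of $a$ and $b$ on $B_2$. Translating and rescaling gives
$$|\mathcal C_\tau(a,b)(x)|\le C\big(\operatorname{avg}_{B(x,2\tau)}(Sa)^2\big)^{1/2}\big(\operatorname{avg}_{B(x,2\tau)}(Sb)^2\big)^{1/2}.$$
Thus $\mathcal C_\tau:H^{1/2,2q}\times H^{1/2,2q}\to L^q$ is bounded uniformly in $\tau$. The claim is clear for $a,b\in C_c^\infty$, and follows in general by density. ∎

**Lemma 5.2.** *Let $J\in H^{1/2}_{\rm loc}$ be described by $\mu$, with $\|\mu\|_\infty$ small. If $N_J=0$, then $N(\mu)=0$.*

*Proof.* The tensors $J$ and $\mu$ are smooth functions of one another. For smooth structures,
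$$N(\mu)=Q(\mu)N_J \tag{5.1}$$
with a smooth matrix function $Q$.

Call a sequence convergent if it is uniformly bounded and converges in $H^{1/2}_{\rm loc}$. Products and compositions with smooth functions preserve such convergence. So $N_J$ acts on compactly supported test functions in $H^{1/2}\cap L^\infty$, and the pairing is continuous in $J$ and in the test function. By mollification, $N_J$ annihilates all such test functions.

Now apply (5.1) to $\mu*\varphi_\tau$ and let $\tau\to0$. For every test function $\psi$ we get $\langle N(\mu),\psi\rangle=\langle N_J,Q(\mu)^\top\psi\rangle=0$. ∎

## 6. Proofs

Fix $\gamma$ and $p$ as in Theorem 2.6, so that $W^{1,p}\subset C^{0,1-\gamma}$ on balls. In Sections 6.1–6.3, constants depend only on $n,\gamma,p$, and $\|\mu\|_\infty$ is small enough for Lemma A.1 to apply. We extend $\mu$ by zero when solving equations on all of $\mathbb C^n$.

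We use the following computation twice. Suppose that $\rho=(\rho_j)$ satisfies $\sum_j\partial_j\rho_j=0$ and $L_i\rho_j-L_j\rho_i=G_{ij}$. Applying $\partial_i$ and summing over $i$ gives
$$\tfrac14\Delta\rho_j=\sum_i\partial_i\Big(\sum_k\big(\mu_i^k\partial_k\rho_j-\mu_j^k\partial_k\rho_i\big)+G_{ij}\Big). \tag{6.1}$$
Lemma A.1 applies to this system, as well as to $P$.

### 6.1. Almost holomorphic maps are almost injective

Fix $\kappa\in(0,1/16]$ with $(1-\kappa)^{-1}\le8^\gamma$. In Section 6.5 we also need $\kappa$ to be small in terms of $n$.

For $A\in GL_n(\mathbb C)$, say that $w$ is *$A$-flat on $B(x,t)$* if
$$\big|A^{-1}(w(y)-w(x))-(y-x)\big|\le\kappa t\qquad\text{for all }y\in B(x,t).$$

**Lemma 6.1.** *There is $\epsilon_1>0$ with the following property. Suppose that $\|\mu\|_\infty\le\epsilon_1$ and that $w$ is $A$-flat on $B=B(x,t)$. Suppose also that some $\tilde w\in W^{1,p}(B;\mathbb C^n)$ satisfies*
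$$t^{-1}\sup_B|A^{-1}(w-\tilde w)|+\big(\operatorname{avg}_B|A^{-1}L\tilde w|^p\big)^{1/p}\le\epsilon_1 .$$
*Then $w$ is $A(I+\Gamma)$-flat on $B(x,t/8)$, for some complex matrix $\Gamma$ with $\|\Gamma\|\le\kappa$.*

*Proof.* Normalize so that $x=0$, $t=1$, $A=I$ and $w(0)=0$. Suppose that there is a sequence of counterexamples with $\epsilon_1\to0$, and put $g=\tilde w-z$. Along the sequence,
$$|g|\le\kappa+o(1),\qquad g(0)\to0,\qquad Lg=L\tilde w+\mu\to0\ \text{ in }L^p .$$
Since $Pg=\sum\partial_j(L_jg)$, Lemma A.1(b) bounds $g$ in $W^{1,p}_{\rm loc}$. Hence $\bar\partial g\to0$ in $L^p_{\rm loc}$. A subsequence converges locally uniformly to a holomorphic map $g_\infty$ with $|g_\infty|\le\kappa$ and $g_\infty(0)=0$.

By the Cauchy estimates, $\Gamma=Dg_\infty(0)$ has norm at most $\kappa$, and $|g_\infty(y)-\Gamma y|\le\kappa/56$ on $B_{1/8}$. So on $B_{1/8}$,
$$|(I+\Gamma)^{-1}w(y)-y|\le(1-\kappa)^{-1}\big(\kappa/56+o(1)\big).$$
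The right side is eventually less than $\kappa/8$, a contradiction. ∎

**Corollary 6.2.** *Let $\|\mu\|_\infty\le\epsilon_1$, and let $w:B_3\to\mathbb C^n$ satisfy $|w-z|\le\kappa/2$. Let $x\in B_2$ and $0<t_*<1$. Suppose that for each $t\in[t_*,1]$ there is $\tilde w\in W^{1,p}(B(x,t);\mathbb C^n)$ with*
$$\sup_{B(x,t)}|w-\tilde w|\le\tfrac12\epsilon_1t^2,\qquad \big(\operatorname{avg}_{B(x,t)}|L\tilde w|^p\big)^{1/p}\le\tfrac12\epsilon_1t .$$
*Then $|w(x)-w(y)|\ge\frac12|x-y|^{1+\gamma}$ for all $y\in B_3$ with $|x-y|\ge t_*$.*

*Proof.* The map $w$ is $I$-flat on $B(x,1)$. By Lemma 6.1 and induction, for each $t=8^{-j}\ge t_*$ it is $A_j$-flat on $B(x,t)$, with $\|A_j^{-1}\|\le(1-\kappa)^{-j}\le t^{-\gamma}$.

If $t_*\le|x-y|<1$, choose such a $t$ with $t/8\le|x-y|<t$. Then
$$|w(x)-w(y)|\ge t^\gamma(|x-y|-\kappa t)\ge\tfrac12|x-y|^{1+\gamma}.$$
If $|x-y|\ge1$, the claim follows from $|w-z|\le\kappa/2$. ∎

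### 6.2. The Main Technical Proposition

Put $c=1/(100n)$. For a map $w$ on $B_3$, write $D_w(r)=\{x\in B_3:|w(x)|<r\}$.

**Proposition 6.3.** *Let $\mu$ be involutive on $B_3$. Let $\eta>0$ be sufficiently small, let $\delta=\eta^{c/100}$, and let $\frac34\le r\le1$. Suppose that $w\in W^{1,p}(B_3;\mathbb C^n)$ satisfies:*

*(H1) $\|w-z\|_{W^{1,p}(B_3)}\le1$ and $|w-z|\le\kappa/2$.*

*(H2) $Pw=0$ on $D_w(r)$, and $\|Lw\|_{L^p(D_w(r))}\le\eta$.*

*(H3) $|w(x)-w(y)|\ge\frac12|x-y|^{1+\gamma}$ whenever $x\in D_w(r-\delta)$, $y\in B_3$ and $|x-y|\ge\eta^{1/3}$.*

*Then there is $w'$ with $\|w'-w\|_{W^{1,p}(B_3)}\le\eta^{3/4}$ such that*
$$Pw'=0\ \text{ on }D_w(r-5\delta),\qquad \|Lw'\|_{L^p(D_w(r-5\delta))}\le\eta^{1+c/2}.$$

*Proof.* Write $D(\cdot)=D_w(\cdot)$, and set
$$s=\eta^c,\qquad\tau=s^2,\qquad\lambda=\delta^{-2}\eta,\qquad m=1+|\nabla w| .$$
Then $\|m\|_{L^p(B_3)}\le C$ and $\tau^{-3n}=\eta^{-0.06}$. Fix a component $w^l$, and put $\rho_j=L_jw^l$ and $\varrho=\sum\rho_j\,d\bar z^j$.

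**Step 1: regularity of the error.** By (H1), $w$ is Hölder continuous with exponent $1-\gamma$. Hence
$$B(x,\delta^2)\subseteq D(r)\qquad\text{for }x\in D(r-\delta). \tag{6.2}$$
By (H2) and involutivity, $\rho\in W^{1,2}_{\rm loc}(D(r))$ solves (6.1) with $G=0$. Apply Lemma A.1(b) on the balls in (6.2). A covering with bounded overlap and Morrey's inequality give
$$\|\nabla\rho\|_{L^p(D(r-\delta))}\le C\lambda,\qquad |\rho(x)|\le C\lambda,\qquad|\rho(x)-\rho(y)|\le C\lambda|x-y|^{1-\gamma}, \tag{6.3}$$
for $x\in D(r-\delta)$ and $|x-y|<\delta^2/2$.

By (2.1) and the identity $L_i\rho_j=L_j\rho_i$,
$$d\varrho=\sum_{j,k}\partial_k\rho_j\,\theta^k\wedge d\bar z^j .$$
Again by (2.1), each $dw^i$ differs from a combination of the $\theta^k$ by a form of size $O(|Lw|)$. Any wedge product of $n+1$ of the $\theta^k$ vanishes. Therefore
$$|d\varrho\wedge dw^1\wedge\dots\wedge dw^n|\le C|\nabla\rho|\,|Lw|\,m^{n-1}. \tag{6.4}$$

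**Step 2: an approximate inverse.** By (H3), for $x\in D(r-\delta)$ and $t\in\{s,\tau\}$,
$$|w(x)-w(y)|\le t\quad\Longrightarrow\quad|x-y|\le Ct^{1-\gamma}. \tag{6.5}$$
Take a partition of unity $\{\chi_i\}$ on $B_{r-2\delta}$ with bounded overlap, with $\operatorname{supp}\chi_i\subset B(\zeta_i,s)$, $|\zeta_i|<r-\delta$, and $|\nabla^k\chi_i|\le C_ks^{-k}$. Choose points $x_i$ with $w(x_i)=\zeta_i$. On $B_{r-2\delta}$ define
$$Z=\sum_i x_i\,\chi_i,\qquad R=\sum_i\rho(x_i)\,\chi_i .$$
If $x\in D(r-2\delta)$ and $w(x)\in\operatorname{supp}\chi_i$, then (6.5) gives $|x-x_i|\le Cs^{1-\gamma}<\delta^2/2$. With (6.3), this yields
$$|Z(w(x))-x|\le Cs^{1-\gamma},\qquad|R(w(x))-\rho(x)|\le C\lambda s^{1-2\gamma}.$$
Every point of $B_{r-2\delta}$ has the form $w(x)$, and $\sum\nabla\chi_i=0$. So the same estimates give
$$|\nabla Z|\le Cs^{-\gamma},\qquad|\nabla^2Z|\le Cs^{-1-\gamma},\qquad|R|\le C\lambda,\qquad|\nabla R|\le C\lambda s^{-2\gamma}.$$

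**Step 3: decomposition of the error.** On $B_{r-2\delta}$ put $\beta=\sum_jR_j\,d\bar Z^j$. On $D(r-2\delta)$ put
$$e^j=\bar z^j-\bar Z^j\circ w,\qquad f=\sum_j(R_j\circ w)\,e^j,$$
$$E=\sum_j(\rho_j-R_j\circ w)\,d\bar z^j-\sum_je^j\,d(R_j\circ w).$$
The product rule gives the identity
$$\varrho=w^*\beta+df+E. \tag{6.6}$$
Step 2 gives the estimates
$$|\beta|+s|\nabla\beta|\le C\lambda s^{-\gamma},\qquad|f|\le C\lambda,\qquad|\nabla f|\le C\lambda s^{-\gamma}m,\qquad|E|\le C\lambda s^{1-3\gamma}m. \tag{6.7}$$

**Step 4: solving on the target.** Given a $1$-form $\alpha\in L^p(D(r-2\delta))$, define a $(0,1)$ current $T[\alpha]$ on $B_{r-2\delta}$ by
$$\langle T[\alpha],\Psi\rangle=\int\alpha\wedge w^*\Psi$$
for test forms $\Psi$ of type $(n,n-1)$. By (4.1), $T[w^*\beta]=\beta^{0,1}$.

Let $\Psi$ be a test form of type $(n,n-2)$. Then $\bar\partial\Psi=d\Psi$, so (4.2) shows that $\bar\partial T[df]=0$. Also $w^*\Psi$ contains the factor $dw^1\wedge\dots\wedge dw^n$. Thus (4.2), (6.4), (6.3) and Hölder's inequality give
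$$|\langle T[\varrho],\bar\partial\Psi\rangle|\le C\|\Psi\|_\infty\int_{D(r-2\delta)}|\nabla\rho|\,|Lw|\,m^{2n-3}\le C\lambda\eta\,\|\Psi\|_\infty .$$
By (6.6), it follows that $\bar\partial(\beta^{0,1}+T[E])$ is a measure of mass at most $C\lambda\eta$. So the smooth form
$$\omega=(\beta^{0,1}+T[E])*\varphi_\tau$$
satisfies $|\bar\partial\omega|\le C\lambda\eta\,\tau^{-2n}$ on $B_{r-3\delta}$.

We next compare $\omega$ with $\beta^{0,1}$. Let $\zeta\in B_{r-3\delta}$. By (6.5), the set $w^{-1}(B(\zeta,\tau))$ lies in a ball of radius $C\tau^{1-\gamma}$. Using (6.7), Hölder's inequality and $2n/p\le\gamma$, we get
$$|T[E]*\varphi_\tau(\zeta)|\le C\lambda s^{1-3\gamma}\tau^{-2n}\int_{w^{-1}(B(\zeta,\tau))}m^{2n}\le C\lambda s^{1-3\gamma}\tau^{-2n+2n(1-\gamma)^2}\le C\lambda s^{3/4}.$$
The last inequality holds because $3\gamma+8n\gamma\le1/4$. Also $|\beta*\varphi_\tau-\beta|\le C\lambda s^{1-\gamma}$ by (6.7). Hence
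$$|\omega-\beta^{0,1}|\le C\lambda s^{3/4}\qquad\text{on }B_{r-3\delta}.$$

Apply Proposition 4.1 twice on $B_{r-3\delta}$. First we find $\omega'$ with
$$\bar\partial\omega'=\bar\partial\omega,\qquad\|\omega'\|_2\le C\lambda\eta\,\tau^{-2n}.$$
Then we find $v_0$ with
$$\bar\partial v_0=\omega-\omega',\qquad\|v_0\|_2\le C\lambda s^{-\gamma}.$$
Let $v=v_0*\varphi_\tau$. On $B_{r-4\delta}$ we have $|\omega'*\varphi_\tau|\le C\lambda\eta\,\tau^{-3n}\le C\lambda s$. Therefore, on this ball,
$$|\bar\partial v-\beta^{0,1}|\le C\lambda s^{3/4},\qquad|v|+|\nabla v|\le C\lambda\eta^{-0.06}. \tag{6.8}$$

**Step 5: the correction.** On $D(r-4\delta)$ let $u^l=f+v\circ w$. By (6.6),
$$\varrho-du^l=E+w^*(\beta^{0,1}-\bar\partial v)+w^*(\beta^{1,0}-\partial v).$$
Expand both sides in the basis $\theta^k,d\bar z^j$, and compare the coefficients of $d\bar z^j$. On the left we get $\rho_j-L_ju^l$. The last term on the right is a combination of the $dw^i$, whose $d\bar z^j$ coefficients are $L_jw^i$. So (6.7) and (6.8) give
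$$|\rho-Lu^l|\le C\lambda s^{3/4}m+C\lambda\eta^{-0.06}|Lw| .$$
Doing this for each $l$, we obtain a map $u$ with
$$\|L(w-u)\|_{L^p(D(r-4\delta))}\le C\lambda s^{3/4}=C\eta^{1+0.73c}. \tag{6.9}$$
Moreover, $|u|\le C\lambda\eta^{-0.06}$ and $|\nabla u|\le C\lambda\eta^{-0.06}m$.

Take $\chi\in C_c^\infty(B_{r-4\delta})$ equal to $1$ on $B_{r-5\delta}$, with $|\nabla\chi|\le C/\delta$. Set $\hat w=w-(\chi\circ w)u$ on $B_3$. Then
$$\|\hat w-w\|_{W^{1,p}(B_3)}\le C\delta^{-1}\lambda\eta^{-0.06}\le C\eta^{0.9}.$$
By Lemma A.1(a) and (6.9), there is $g$ with
$$Pg=\sum_j\partial_j\big(\mathbf 1_{D(r-5\delta)}L_j\hat w\big),\qquad\|g\|_{W^{1,p}(B_3)}\le C\eta^{1+0.73c}.$$
For small $\eta$, the map $w'=\hat w-g$ has all the required properties. ∎

### 6.3. Proof of the Quantitative Theorem

We may assume that $\mu\ne0$. By Lemma A.1(a) there is $w_0$ with $Pw_0=0$ on $B_3$ and
$$\|w_0-z\|_{W^{1,p}(B_3)}+\|Lw_0\|_{L^p(B_3)}\le\eta_0:=C\|\mu\|_\infty .$$
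Define
$$\eta_{k+1}=\eta_k^{1+c/2},\qquad\delta_k=\eta_k^{c/100},\qquad r_0=1,\qquad r_{k+1}=r_k-6\delta_k .$$
If $\epsilon_0$ is small, then $r_k\ge3/4$ for all $k$.

We claim that Proposition 6.3 can be applied indefinitely, producing $w_{k+1}$ from $(w_k,r_k,\eta_k)$. Suppose that $w_0,\dots,w_k$ have been constructed. We verify the three hypotheses for $w_k$.

For $i\le k$ we have $\|w_k-w_i\|_{W^{1,p}(B_3)}\le C\eta_i^{3/4}$. This gives (H1). It also gives
$$D_{w_{i+1}}(r_{i+1})\subseteq D_{w_i}(r_i-5\delta_i)\qquad(i<k), \tag{6.10}$$
and (H2) follows.

For (H3), let $x\in D_{w_k}(r_k-\delta_k)$. By (6.10) and (6.2), $B(x,\delta_i^2)\subseteq D_{w_i}(r_i)$ for every $i\le k$. Given $t\in[\eta_k^{1/3},1]$, let $i$ be the largest index in $\{1,\dots,k\}$ with $t\le\delta_i^2$. If there is no such index, let $i=0$. In either case,
$$\|Lw_i\|_{L^p(B(x,t))}\le\eta_i .$$
We also have $t\ge\eta_i^{1/3}$, because either $i=k$ or $t>\delta_{i+1}^2$. Hence
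$$\sup|w_k-w_i|\le C\eta_i^{1/12}t^2,\qquad\big(\operatorname{avg}_{B(x,t)}|Lw_i|^p\big)^{1/p}\le C\eta_i\,t^{-\gamma}\le C\eta_i^{1/3}t .$$
Corollary 6.2, with $\tilde w=w_i$, now gives (H3). This proves the claim.

The maps $w_k$ converge in $W^{1,p}(B_3)$ to a map $w$ satisfying (b). Since $B_{1/2}\subseteq D_{w_k}(r_k-\delta_k)$ for every $k$, we obtain (a). Passing to the limit in (H3) gives the lower bound in (c), for all $x\in B_{1/2}$ and $y\in B_3$. The upper bound is Morrey's inequality. By invariance of domain, $w$ is a chart on $B_{1/2}$.

For (d), note that $Pf=0$, so $f\in W^{1,p}_{\rm loc}(V)$ by Lemma A.1(b). Thus $F=f\circ w^{-1}$ is continuous on $w(V)$. The lower bound just proved shows that the full preimage of $w(V)$ in $B_3$ is $V$. For a test form $\Psi$ of type $(n,n-1)$ on $w(V)$, (4.1) and (4.2) give
$$\int F\,\bar\partial\Psi=\int f\,w^*d\Psi=-\int df\wedge w^*\Psi=0 .$$
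The last equality holds because $df,dw^1,\dots,dw^n$ all lie in the span of $\theta^1,\dots,\theta^n$. Hence $F$ is holomorphic. ∎

### 6.4. Two Regularity Results

**Proposition 6.4.** *Let $q>1$. Suppose that $\mu$ is locally the a.e. limit of smooth $\mu_\nu$ with $\|\mu_\nu\|_\infty\le\epsilon'$ and $\|N(\mu_\nu)\|_{L^q}\to0$. If $\epsilon'$ is small in terms of $n$ and $q$, then $\mu$ is involutive.*

*Proof.* We may assume that $q\le2$. Take $p\ge2$ so large that $1/q_0:=1/q+1/p<1$. Take $\epsilon'$ so small that Lemma A.1 holds for all exponents in $[q_0,p]$. Write $L^\nu$ and $P^\nu$ for the operators associated with $\mu_\nu$.

Let $Pf=0$ near the closure of a small ball $B$ on which the $\mu_\nu$ are defined. By Lemma A.1(b), $f\in W^{1,p}(B)$. Use Lemma A.1(a) to solve
$$P^\nu g_\nu=\sum_j\partial_j\big(\mathbf 1_B(L_j^\nu-L_j)f\big).$$
By dominated convergence, $\nabla g_\nu\to0$ in $L^p$. The function $f_\nu=f-g_\nu$ solves $P^\nu f_\nu=0$ in $B$, so it is smooth there.

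Put $\rho^\nu=L^\nu f_\nu$ and $\rho=Lf$. Then $\rho^\nu\to\rho$ in $L^p(B)$ and $\sum\partial_j\rho_j^\nu=0$. Moreover,
$$L_i^\nu\rho_j^\nu-L_j^\nu\rho_i^\nu=-\sum_kN_{ij}^k(\mu_\nu)\,\partial_kf_\nu\longrightarrow0\quad\text{in }L^{q_0}(B).$$
By (6.1) and Lemma A.1(b), the sequence $\rho^\nu$ is bounded in $W^{1,q_0}_{\rm loc}(B)$. So $\nabla\rho^\nu\to\nabla\rho$ weakly in $L^{q_0}_{\rm loc}$.

Since $\mu_\nu\to\mu$ boundedly a.e., we may pass to the limit and obtain $L_i\rho_j=L_j\rho_i$. Thus $\rho$ solves (6.1) with $G=0$. Lemma A.1(b) now gives $\rho\in W^{1,p}_{\rm loc}(B)$. ∎

**Proposition 6.5.** *Suppose that $\Omega=h\,\theta^1\wedge\dots\wedge\theta^n$ is closed, and that $\|\mu\|_\infty+\|h-1\|_\infty\le2\epsilon$. If $\epsilon$ is small in terms of $n$, then $\mu$ is involutive.*

*Proof.* By translation and scaling, it suffices to consider $f\in W^{1,2}(B_3)$ with $Pf=0$, and to prove the conclusion on $B_1$. Put $\rho=Lf$.

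Let $\psi$ be a test function. Pair $\Omega$ with the exact forms obtained by wedging $d\psi$ with $n-1$ of the $d\bar z^k$. Pair it also with those obtained by wedging $df\wedge d\psi$ with $n-2$ of the $d\bar z^k$; this is justified by mollifying $f$. Using (2.1), we get
$$\int h\,L_i\psi=0,\qquad\int h\,(\rho_jL_i\psi-\rho_iL_j\psi)=0. \tag{6.11}$$
Define
$$\Lambda_i\phi=\bar\partial_i(h\phi)-\sum_k\partial_k(h\mu_i^k\phi).$$
The second identity in (6.11) says that $\Lambda_i\rho_j=\Lambda_j\rho_i$. The first, applied to the product $\phi\psi$, says that $\Lambda_i\phi=hL_i\phi$ whenever $\phi\in W^{1,2}$.

Fix $\chi'\in C_c^\infty(B_3)$ equal to $1$ on $B_2$, and set $M_i\phi=(\Lambda_i-\bar\partial_i)(\chi'\phi)$. The definition of $\Lambda_i$ shows that $M_i:L^2\to W^{-1,2}$ has norm at most $C\epsilon$. The formula $\Lambda_i=hL_i$ shows the same for $M_i:W^{1,2}\to L^2$. Hence the operator
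$$(K\phi)_j=\big(1-\tfrac14\Delta\big)^{-1}\sum_i\partial_i(M_i\phi_j-M_j\phi_i)$$
has norm at most $1/2$ on both $L^2(\mathbb C^n)$ and $W^{1,2}(\mathbb C^n)$.

Take $\chi\in C_c^\infty(B_2)$ equal to $1$ on $B_1$, and let $\phi=\chi\rho$. Then
$$\sum_j\partial_j\phi_j\in L^2,\qquad\Lambda_i\phi_j-\Lambda_j\phi_i=h(\rho_jL_i\chi-\rho_iL_j\chi)\in L^2 .$$
Apply $\partial_i$ to the second relation and sum, as in (6.1). This shows that $\phi-K\phi\in W^{1,2}$.

The Neumann series for $(I-K)^{-1}$ converges on both spaces, so $\phi\in W^{1,2}$. Thus $\rho\in W^{1,2}(B_1)$. On $B_1$, the identity $\Lambda_i\rho_j=\Lambda_j\rho_i$ now reads $hL_i\rho_j=hL_j\rho_i$. ∎

### 6.5. Qualitative Results

**Proof of Theorem 2.2.** Fix $\gamma=1/(100n)$, $p=2n/\gamma$ and $\sigma=\kappa/4$. Let $\epsilon'$ be as in Proposition 6.4.

The implication (ii)⇒(iii) is trivial, and (iii)⇒(iv) is Proposition 6.4. For (iv)⇒(i), rescale a small ball $B(x,6t)$ to $B_3$ and apply Theorem 2.6. Part (b) of that theorem gives $|w-z|\le\sigma t$ if $\epsilon$ is small.

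It remains to prove (i)⇒(ii). Let $w$ be the given chart on $B(x_0,t)$. It lies in $W^{1,p}_{\rm loc}$ by Lemma A.1(b). For each $x\in B(x_0,t/2)$, it is $I$-flat on $B(x,t/2)$. Apply Lemma 6.1 repeatedly with $\tilde w=w$. For each $\tau=8^{-\nu}t/4$ we find a matrix $A=A(x,\nu)$ such that $w$ is $A$-flat on $B(x,2\tau)$.

Let $w_\nu=w*\varphi_\tau$, and write the Beltrami system in matrix form as $\bar\partial w=(\partial w)\mu$. Flatness and an integration by parts give
$$\|A^{-1}\partial w_\nu(x)-I\|\le C_n\kappa\le\tfrac12 .$$
Lemma A.1(b) gives $\operatorname{avg}_{B(x,\tau)}|A^{-1}\partial w|^2\le C$. On $B(x_0,t/2)$ we may therefore define the smooth matrix
$$\mu_\nu=(\partial w_\nu)^{-1}\bar\partial w_\nu=(\partial w_\nu)^{-1}\big(((\partial w)\mu)*\varphi_\tau\big).$$
The two estimates above show that
$$|\mu_\nu(x)|\le C\|\mu\|_\infty,\qquad|\mu_\nu(x)-\mu(x)|\le C\big(\operatorname{avg}_{B(x,\tau)}|\mu-\mu(x)|^2\big)^{1/2}.$$
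So $\|\mu_\nu\|_\infty\le\epsilon'$ if $\epsilon$ is small, and $\mu_\nu\to\mu$ a.e.

Finally, $L^\nu w_\nu=0$ implies $[L^\nu_i,L^\nu_j]w_\nu=0$. Since $\partial w_\nu$ is invertible, $N(\mu_\nu)=0$. ∎

**Proof of Theorem 2.3.** Case (b) is Proposition 6.5. In case (a),
$$N(\mu*\varphi_\tau)=N(\mu*\varphi_\tau)-N(\mu)*\varphi_\tau .$$
Locally, the right side is a finite sum of commutators $\pm\mathcal C_\tau(a,b)$, where $a$ and $b$ are cut off entries of $\mu$. By Lemma 5.1 it tends to $0$ in $L^q_{\rm loc}$. So condition (iii) of Theorem 2.2 holds. ∎

**Proof of Theorem 2.4.** Given $x_0\in M$, choose smooth coordinates in which $J(x_0)$ is the standard structure. By continuity, $\|\mu\|_\infty$ is as small as we like on a small ball about $x_0$. On such a ball $\mu$ is involutive:

- In case (a), use Lemma 5.2 and Theorem 2.3(a).
- In case (b), write the closed form as $h\,\theta^1\wedge\dots\wedge\theta^n$, normalize so that $h(x_0)=1$, and use Theorem 2.3(b).
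- In case (c), use (5.1) and Proposition 6.4.

Theorem 2.6 now gives a chart near $x_0$. By part (d) of that theorem, the transition maps between these charts are holomorphic, and every $W^{1,2}_{\rm loc}$ solution of $df\circ J=i\,df$ is holomorphic in them. Conversely, holomorphic functions of a chart are such solutions, by the chain rule. A complex structure is determined by its holomorphic functions, so it is unique.

On a sufficiently small ball we may take $\gamma$ as small and $p$ as large as we like. Since transition maps are biholomorphic, the stated regularity holds for every chart. ∎

## 7. Hölder Spaces

For Hölder continuous structures, the charts are classical and gain one derivative.

**Corollary 7.1.** *Let $0<\alpha<1$, and let $J$ be an almost complex structure of class $C^\alpha$ on a smooth manifold. The following are equivalent.*

*(i) Near each point there is a $J$-holomorphic $C^{1,\alpha}$ coordinate system.*

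*(ii) Near each point there is a continuous, nowhere vanishing, closed $(n,0)$ form.*

*Proof.* If (i) holds, take the form $dw^1\wedge\dots\wedge dw^n$.

Suppose that (ii) holds. Choose coordinates as in the proof of Theorem 2.4, and rescale so that $\|\mu\|_{C^\alpha(B_3)}$ is small. Let $w$ be given by Theorem 2.6. Then $P(w^k-z^k)=\sum_j\partial_j\mu_j^k$. The interior Schauder estimate for divergence form equations gives
$$\|w-z\|_{C^{1,\alpha}(B_{1/4})}\le C\big(\|w-z\|_{L^\infty(B_{1/2})}+\|\mu\|_{C^\alpha(B_3)}\big).$$
The right side is small, so $w$ is a $C^{1,\alpha}$ diffeomorphism on $B_{1/4}$. ∎

## 8. Examples

**Example 8.1 (The order $1/2$).** Let $n=2$, $\epsilon>0$ and $x=\operatorname{Re}z_1$. Set
$$a=\sqrt{2\epsilon/\nu}\,\sin\nu x,\qquad b=\sqrt{2\epsilon/\nu}\,\cos\nu x .$$
Let $\mu_\nu$ have entries $\mu_2^1=\epsilon\bar z_1+a$ and $\mu_1^1=b$, with the other entries zero. Since $ab'-a'b=-2\epsilon$, we find
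$$N_{12}^1(\mu_\nu)=\tfrac12\big(a'+\epsilon\bar z_1b'\big),\qquad N^2_{12}(\mu_\nu)=0 .$$
Thus $N(\mu_\nu)\to0$ as distributions. However, $\mu_\nu$ converges locally in $C^\alpha$ for every $\alpha<1/2$, and its smooth limit has $N_{12}^1=\epsilon$.

So $N$ has no continuous extension to $C^\alpha$ with $\alpha<1/2$, or to $H^{s,r}$ with $s<1/2$. The example also shows that convergence in $L^q$ cannot be replaced by convergence as distributions in Theorem 2.2(iii).

**Example 8.2 (Large oscillation).** We use a winding map, as in [He]. Write points of $\mathbb C^2$ as $x+iy$ with $x,y\in\mathbb R^2$. Let $\Phi$ fix $x$ and $|y|$ and double the polar angle of $y$. Let $J$ be the pullback of the standard structure by $\Phi$.

Then $J$ is bounded and $|\nabla J|\le C/|y|$. So $J\in W^{1,q}_{\rm loc}$ for every $q<2$, and $N_J=0$.

Let $f$ be a continuous $W^{1,2}$ solution of $df\circ J=i\,df$ on a ball centered at $0$. Then
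$$\big(f(x+iy)-f(x-iy)\big)^2=G\circ\Phi,$$
where $G$ is continuous, holomorphic off $\mathbb R^2$, and zero on $\mathbb R^2$. By Radó's theorem $G$ is holomorphic on the whole ball. Since it vanishes on $\mathbb R^2$, it vanishes identically.

Thus every such $f$ is even in $y$, and there is no chart near $0$. In contrast with the case $n=1$, boundedness of $J$ alone is not enough.

## Appendix A. Elliptic PDEs

The following perturbation result is standard; see Meyers [Me]. We recall the argument, because we need a range of exponents on both sides of $2$.

**Lemma A.1.** *Let $1<q_0\le2\le p<\infty$. Let $\mathcal Qu=\Delta u+\operatorname{div}(a\nabla u)$ act on $\mathbb C^N$-valued functions on $\mathbb R^{2n}$. If $\|a\|_\infty$ is small in terms of $n,N,q_0,p$, then the following hold for every $r\in[q_0,p]$.*

*(a) For each $F\in L^r(\mathbb R^{2n})$ there is $u$ with $\mathcal Qu=\operatorname{div}F$ and $\|\nabla u\|_r\le C\|F\|_r$.*

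*(b) Suppose that $u\in W^{1,q_0}(B(x,t))$ solves $\mathcal Qu=\operatorname{div}F$, with $F\in L^r(B(x,t))$. Then $u\in W^{1,r}_{\rm loc}$, and*
$$\|\nabla u\|_{L^r(B(x,t/2))}\le C\big(\|F\|_{L^r(B(x,t))}+t^{-1}\|u\|_{L^r(B(x,t))}\big).$$

*Proof.* The Calderón–Zygmund operator $\mathcal R=\nabla\Delta^{-1}\operatorname{div}$ is bounded on $L^r$, uniformly for $r\in[q_0,p]$. For (a), take $\nabla u=(I+\mathcal Ra)^{-1}\mathcal RF$. This is the only solution with gradient in $L^r$, up to constants, and the Neumann series does not depend on $r$.

For (b), let $\chi$ be a cutoff function. Then
$$\mathcal Q(\chi u)=\operatorname{div}\big(\chi F+2u\nabla\chi+a(u\nabla\chi)\big)-F\cdot\nabla\chi-u\Delta\chi+(a\nabla u)\cdot\nabla\chi .$$
The sum of the last three terms has compact support and integral zero. It is therefore the divergence of a compactly supported field with one more derivative. Applying (a) and the Sobolev inequality finitely many times gives $u\in W^{1,r}_{\rm loc}$.

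The same identity shows that, for every ball $B(x',t')\subseteq B(x,t)$,
$$t'\|\nabla u\|_{L^r(B(x',t'/2))}\le C\big(t\|F\|_r+\|u\|_r\big)+C\|a\|_\infty\,t'\|\nabla u\|_{L^r(B(x',3t'/4))}.$$
Take the supremum of the left side over all such balls. It is finite after decreasing $t$ slightly. Covering $B(x',3t'/4)$ by boundedly many balls of radius $t'/8$ bounds the last term by $C\|a\|_\infty$ times this supremum. The last term can thus be absorbed. ∎
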